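\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\bP}{\mathbb P}
\newcommand{\bC}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}

\title{Moduli of quintic threefolds with canonical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
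We describe the moduli space of polarized Calabi--Yau threefolds with canonical singularities and the Hilbert polynomial of the quintic. It is connected and has four irreducible components, of dimensions $101$, $100$, $100$ and $102$. The first consists of hypersurfaces and one further irreducible divisor, and its points are points of a K-moduli space of pairs $(\bP^4,cY)$. As an application, the quintic shares a non-collapsed Ricci-flat limit with a Calabi--Yau manifold of different topology. We also construct three divisors of limits of quintics on which the hyperplane class is not Cartier.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

To compactify a moduli space of Calabi--Yau manifolds, one first has to add the limits with canonical singularities. For quartic K3 surfaces this step rests on a theorem of Mayer \cite{May72}: a polarized K3 surface of degree $4$ is a quartic in $\bP^3$, hyperelliptic, or unigonal. The hyperelliptic and unigonal divisors govern the birational geometry of the moduli space. This was predicted by Laza and O'Grady \cite{LO19} and proved by Ascher, DeVleming and Liu \cite{ADL}, who realized every such K3 surface as an anticanonical divisor in a Gorenstein degeneration of $\bP^3$.

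In this paper we prove the counterpart of Mayer's theorem for the quintic threefold and determine the resulting moduli space. There is no locally symmetric period space to guide us, and the answer turns out to be reducible.

We first fix some notation. A \emph{numerical quintic} $(Y,L)$ is a complex projective threefold $Y$ with canonical singularities, together with an ample line bundle $L$, such that
\[
\omega_Y\cong\cO_Y,\qquad H^1(Y,\cO_Y)=0,\qquad L^3=5,\qquad h^0(Y,L)=5 .
\]
We do not assume that $Y$ is $\bQ$-factorial or smoothable, or that its singularities are isolated. Let $\fM$ be the moduli space of numerical quintics \cite[Chapter 8]{Vie95}. Let $\fQ^\circ\subset\fM$ be the open set of quintic hypersurfaces, and $\fQ$ its closure.

\begin{thm}\label{mthm:class}
Let $(Y,L)$ be a numerical quintic which is not a quintic hypersurface.
\begin{enumerate}
\item The system $|L|$ has a single base point and defines a map of degree two onto a quadric. The section ring of $L$ embeds $Y$ in $\bP(1^5,2,3,3)$, with coordinates $x_0,\dots,x_4,y,m_1,m_2$, by the equations
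\begin{equation}\label{eq:main}
\rank\begin{pmatrix}x_0&x_1&g&m_1\\ x_1+\epsilon x_3&x_2&y&m_2\end{pmatrix}\le 1,\qquad m_im_j=P_{ij}(x,y).
\end{equation}
Here $\epsilon\in\{0,1\}$, and $g$ is a nonzero quadratic form in $x_2,x_3,x_4$.
\item The point $[(Y,L)]$ lies in $\fQ$ if and only if $\epsilon=0$ and the matrix $P=(P_{ij})$ can be chosen of the form
\begin{equation}\label{eq:sym}
P=f\begin{pmatrix}x_0&x_1\\x_1&x_2\end{pmatrix}+\eta\begin{pmatrix}g^2&gy\\gy&y^2\end{pmatrix},
\end{equation}
where $f,\eta\in\bC[x,y]$ have degrees $5$ and $2$.
\end{enumerate}
\end{thm}

We call these varieties \emph{Horikawa threefolds}, after their surface sections \cite{Hor75}. The entries of the first three columns in \eqref{eq:main} cut out a subscheme of $\bP(1^5,2)$ which has length $0$, $1$ or $2$, or is a line. This divides $\fM\setminus\fQ^\circ$ into four strata $\fM_0,\fM_1,\fM_2,\fM_\infty$.

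\begin{thm}\label{mthm:moduli}
The moduli space $\fM$ has the following structure.
\begin{enumerate}
\item Its irreducible components are $\fQ$, $\overline{\fM}_0$, $\overline{\fM}_1$ and $\overline{\fM}_\infty$. Their dimensions are $101$, $100$, $100$ and $102$.
\item The complement $\fQ\setminus\fQ^\circ$ is the irreducible divisor $\overline{\fM}_2$. Its general member has two nodes and no other singularities.
\item The general member of $\fM_0$ is smooth and has Picard number at least two.
\item The space $\fM$ is connected. All four components contain the threefold
\[
Y_*=\bigl(w^2=v^{13}+u(u^{25}+x_3^5+x_4^5)\bigr)\subset\bP(1,2,5,5,13)_{[u,v,x_3,x_4,w]},\qquad L=\cO(5).
\]
\end{enumerate}
\end{thm}

A smooth limit of quintic threefolds is again a quintic, by Ottem and Schreieder \cite{OS20}. In contrast, a single passage through a threefold with canonical singularities can change the topology.

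\begin{cor}\label{cor:GH}
The threefold $Y_*$ has a polarized smoothing to quintics, and another to Calabi--Yau manifolds not homeomorphic to the quintic. The Ricci-flat metrics on the two families have the same non-collapsed Gromov--Hausdorff limit.
\end{cor}

Our next result is an analogue of \cite[Proposition 6.1(3)]{ADL}. It places $\fQ$ in the K-moduli space of log Fano pairs $(\bP^4,cY)$, with $Y$ a quintic, constructed in \cite{ADL19}.

\begin{thm}\label{mthm:K}
Every $[(Y,L)]\in\fQ$ is an anticanonical divisor in a Gorenstein canonical Fano degeneration $X$ of $\bP^4$. For rational $c<1$ sufficiently close to $1$, the assignment $Y\mapsto(X,cY)$ is a bijection from $\fQ$ onto the set of points of the K-moduli space at which $Y$ has canonical singularities and the limit of the hyperplane class is Cartier along $Y$.
\end{thm}

On a canonical limit of quartic surfaces the hyperplane class is automatically Cartier. This fails for threefolds. Let $\fQ_{12}$ be the closure of the locus of smooth quintics, polarized by $\cO(12)$, in the corresponding moduli space of Calabi--Yau threefolds with canonical singularities. Let $\Mat$ be the space of $2\times2$ matrices and $\Mat_0=(\det=0)$ the node, with $\SL_2$ acting by left multiplication.

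\begin{thm}\label{mthm:Weil}
Let $G\subset\SL_2$ be $\{\pm1\}$, the binary dihedral group of order $12$, or the binary tetrahedral group. Then $\fQ_{12}$ contains a prime divisor whose general member has a singularity isomorphic to $\Mat_0/G$. These three divisors are distinct, and none is contained in the image of $\fQ$.
\end{thm}

Our description is therefore complete when the polarization is a line bundle, but not beyond that. We do not know whether $\fQ_{12}$, or its analogue for a larger index, has further such divisors. Nor do we determine the K-moduli walls for the quintic.

\subsection*{Sketch of proofs}
In Section \ref{sec:geom} we show that there is no analogue of a unigonal K3 surface. A parity argument excludes fixed divisors and pencils. The main difficulty is to exclude elliptic fibrations with a section contracted into the singular locus. Their fibers would have degree one, so they could not break, and this contradicts Riemann--Roch on the base.

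In Section \ref{sec:hor} we find the equations of the remaining threefolds. The space of branch divisors jumps along the four strata, and a Koszul complex computes the jump. On $\fM_1$ and $\fM_\infty$ it is large enough to produce new components. To decide which threefolds are limits of hypersurfaces, we study the first order deformations that are odd under the covering involution.

In Section \ref{sec:weil} we degenerate $\bP^4$ using representations of $\SL_2$. Section \ref{sec:proofs} contains the proofs of the main theorems.

\subsection*{Prior and related works}
Horikawa \cite{Hor75} classified numerical quintic surfaces, whose moduli space has two components. Their canonical rings were studied by Griffin \cite{Gri85} and Reid \cite{Rei90,Rei}. The formats \eqref{eq:main} and \eqref{eq:sym} and the smoothing \eqref{eq:smoothing} come from their work. In particular, Reid constructed the limit of quintic threefolds with two nodes; see also \cite{OS20}.

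Ottem and Schreieder \cite{OS20} proved that a smooth numerical quintic of Picard number one is a hypersurface, which settles a case of a question of Mori \cite{Mor75}. Like them, we argue according to the image of $|L|$, but their arguments use both smoothness and the Picard number.

The first Calabi--Yau threefold with canonical singularities and two different smoothings is due to Gross \cite{Gro97}. Cyclic quotients of nodes on Calabi--Yau threefolds were studied by Davies \cite{Dav13}. Section \ref{sec:weil} uses Mori's weighted degenerations \cite{Mor75} and Popov's contraction of a group action \cite{Pop87}. It was suggested by the threefold $X_u$ of \cite{ADL}, whose singular point is a binary dihedral quotient of the node.

\section{Preliminaries}

We work over $\bC$ and follow the terminology of \cite{KM98}. Let $(Y,L)$ be a numerical quintic and put $R=\bigoplus_{k\ge0}H^0(Y,kL)$. Kodaira vanishing and Serre duality give $H^i(Y,kL)=0$ for $i=1,2$ and all $k$. Hence $R$ is a normal Gorenstein domain. By Riemann--Roch its Hilbert series is
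\begin{equation}\label{eq:hilb}
(1-t^5)/(1-t)^5 .
\end{equation}
Gorenstein canonical singularities are the Gorenstein rational ones, and rationality is an open condition in flat families \cite{Elk78}. Thus small polarized deformations of numerical quintics are numerical quintics, and their section rings form flat families. Since $Y$ is not uniruled, the linear algebraic group $\mathrm{Aut}(Y,L)$ is finite.

Fix a crepant birational morphism $Y'\to Y$ with $Y'$ terminal and $\bQ$-factorial \cite[Section 6.3]{KM98}. We denote all pullbacks of $L$ by $L$.

\begin{lem}\label{lem:parity}
Every Weil divisor on $Y'$ is Cartier. For any two divisors $D_1,D_2$ on $Y'$, the integer $D_1\cdot D_2\cdot(D_1+D_2)$ is even.
\end{lem}

\begin{proof}
A $\bQ$-Cartier Weil divisor on a Gorenstein terminal threefold is Cartier \cite[Lemma 5.1]{Kaw88}. Since $K_{Y'}\sim0$, Riemann--Roch shows that the integer equals $2\bigl(\chi(D_1+D_2)-\chi(D_1)-\chi(D_2)\bigr)$.
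\end{proof}

We need one result on K-stability.

\begin{thm}[{\cite[Theorem 2.10]{ADL}}]\label{thm:ADL}
For each $n\ge2$ there is $c_n<1$ with the following property. Let $X$ be a klt Fano $n$-fold and $D\sim_{\bQ}-K_X$ an effective Weil divisor such that $(X,D)$ is plt. Then $(X,cD)$ is uniformly K-stable for all rational $c\in(c_n,1)$.
\end{thm}

\section{Geometry of numerical quintics}\label{sec:geom}

In this section we determine the image $Z\subset\bP^4$ of the rational map defined by $|L|$. It is not contained in a hyperplane.

\subsection{Fixed divisors}

\begin{lem}\label{lem:fixed}
We have $\dim Z\ge2$ and $\dim\Bs|L|\le1$.
\end{lem}

\begin{proof}
On $Y'$ write $|L|=|M|+\Phi$, where $\Phi$ is the fixed part. The product of $L$, a movable divisor and an effective divisor is always nonnegative.

Suppose that $Z$ is a curve. Since $H^1(\cO_{Y'})=0$, we have $M\sim aF$, where $F$ moves in a pencil and $a\ge4$. From $0<aL^2F\le5$ we get $L^2F=1$. Then $1=aLF^2+LF\Phi$ gives $LF^2=0$. Hence $LF(L+F)=1$, contradicting Lemma \ref{lem:parity}.

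So $\dim Z\ge2$, and we claim that $LM^2\ge3$. If $Z$ is a surface, the intersection of two general members of $|M|$ contains at least $\deg Z\ge3$ general fibers. If $Z$ is a threefold, let $\widehat M$ be the free part of $|M|$ on a resolution. Then $LM^2\ge L\widehat M^2\ge\widehat M^3\ge3$, because $Y$ is not birational to a quadric.

Assume now that $L^2\Phi>0$. Then $LM^2+LM\Phi=L^2M\le4$, so $LM\Phi\le1$. But $LM\Phi\equiv LM(L+M)\pmod 2$ is even, so it vanishes. The Hodge index theorem gives $L\Phi^2\le0$, and therefore $L^2\Phi=LM\Phi+L\Phi^2\le0$. This is a contradiction. Thus $\Phi$ is exceptional over $Y$.
\end{proof}

Consequently two general sections $x_3,x_4\in R_1$ form a regular sequence. They cut out a connected Gorenstein curve $\Gamma$ with
\[
L\cdot\Gamma=5,\qquad \omega_\Gamma\cong\cO_\Gamma(2L),\qquad R/(x_3,x_4)=\textstyle\bigoplus_kH^0(\Gamma,kL).
\]
By Bertini's theorem $\Gamma$ is smooth away from $\Bs|L|$.

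\subsection{Elliptic fibrations}

\begin{prop}\label{prop:nosurface}
The variety $Z$ is not a surface.
\end{prop}

\begin{proof}
Assume that it is. Resolve the map $Y\dashrightarrow Z$, take the Stein factorization, and let $C\subset Y$ be the image of a general fiber. The curve $\Gamma$ contains at least three such curves, so $L\cdot C=1$. Since $C$ meets another component of $\Gamma$, the inclusion $\omega_C\subset\omega_\Gamma|_C$ is strict. Hence $2p_a(C)-2<2$. As $Y$ is not uniruled, $C$ is a smooth elliptic curve. The elements of $R_1$ restrict to multiples of a single section on $C$, whose zero $p_C$ lies in $\Bs|L|$.

\smallskip
\textbf{Step 1: the family of fibers.}
Choose a smooth projective model $B$ of the base of the fibration on which the map to $Z$, the map $C\mapsto p_C$, and the map to the Chow variety of $Y$ are all morphisms. A resolution of $Y$ has no holomorphic $1$-forms or $2$-forms, so $q(B)=p_g(B)=0$. Let $U$ be the normalization of the incidence variety in $B\times Y$. It has a birational morphism $\pi:U\to Y$ and an equidimensional morphism $\psi:U\to B$. The points $p_C$ define a section $\sigma$ of $\psi$.

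The bundle $L$ is $\psi$-ample of degree one. Therefore $\psi^*E$ is a prime divisor for every prime divisor $E\subset B$, and every vertical divisor is a pullback. It follows that on $U$ we have
\[
|L|=\sigma+\psi^*\Psi+\psi^*|H|,
\]
where $H$ is the pullback of the hyperplane class of $Z$ and $\Psi\ge0$. In particular $\sigma$ is Cartier, so $U$ is smooth along $\sigma$. The divisor $K_U-\pi^*K_Y$ is effective and $\pi$-exceptional, and it has degree zero on $C$. Hence it equals $\psi^*A$ for some $A\ge0$. Put $D=H+\Psi$ and $N=L|_\sigma$, and identify $\sigma$ with $B$. Adjunction gives
\begin{equation}\label{eq:KB}
K_B=A+N-D .
\end{equation}
The class $N$ is nef. Moreover $N^2=0$, because $\pi(\sigma)\subset\Bs|L|$. For every divisor $E$ on $B$ we have $L^2\cdot\psi^*E=(N+D)\cdot E$.

\smallskip
\textbf{Step 2: $N\cdot E=D\cdot E=0$ for each component $E$ of $A+\Psi$.}
The surface $\psi^*E$ is contracted by $\pi$ onto a curve $C_0$; for components of $\Psi$ this uses Lemma \ref{lem:fixed}. Hence $(N+D)\cdot E=0$. For general $b\in E$, the fiber $U_b$ is an integral curve of arithmetic genus one, finite and birational over $C_0$. There are only finitely many such curves over $C_0$. Indeed, each is either the normalization, or is obtained from it by pinching a length two subscheme supported over the singular points of $C_0$. On each of them $L$ has a unique section up to scaling, and its zero is $\sigma(b)$. So $\pi(\sigma(b))$ takes finitely many values and is constant along $E$. Thus $N\cdot E=0$, and the claim follows.

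\smallskip
\textbf{Step 3: Riemann--Roch.}
We have $5=L^3=N^2+(N+D)D=ND+D^2$. By Step 2,
\[
D^2=DH=H^2+H\Psi\ge\deg Z\ge3 .
\]
By \eqref{eq:KB} and Step 2, $\chi(B,D)=1+D^2-\frac12ND$. So $ND$ is even, and $(ND,D^2)$ is $(0,5)$ or $(2,3)$.

In the first case $h^0(Y,L)\ge h^0(B,D)\ge\chi(B,D)=6$, which is false. In the second case $H^2=\deg Z=3$ and $H\Psi=0$. A general member of $|H|$ is then birational to a twisted cubic. However,
\[
(K_B+H)H=(A+N-\Psi)H\ge NH=ND=2,
\]
which is again a contradiction.
\end{proof}

\subsection{Double quadrics}

\begin{prop}\label{prop:double}
Suppose that $(Y,L)$ is not a quintic hypersurface. Then $|L|$ has a single base point $p$, and $Y\dashrightarrow Z$ has degree two onto a quadric. The curve $\Gamma$ is smooth and hyperelliptic of genus $6$, the point $p$ is a Weierstrass point, and $L|_\Gamma\sim5p$. The covering involution is induced by an automorphism $\iota$ of $R$ which is the identity on $R_1$.
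\end{prop}

\begin{proof}
By the above, $Z$ is a hypersurface, of degree $e\ge2$ say. The degree $d$ of $Y\dashrightarrow Z$ satisfies $de\le5$. If $e=5$, then the coordinate ring of $Z$ equals $R$ by \eqref{eq:hilb}, contrary to our assumption. So $e\le4$, and a resolution of $Z$ has $p_g=0$. Hence $d\ge2$, which forces $d=e=2$.

Let $C$ be the closure of $\Gamma\setminus\Bs|L|$. It is irreducible by Bertini's theorem, and it maps with degree two onto a conic. If $C$ were disjoint from $\Bs|L|$, it would be a connected component of $\Gamma$ of degree $4$, which is impossible. So $L\cdot C=5$ and $\Gamma=C$, and the base divisor on the normalization of $\Gamma$ is one reduced point. Thus $\Bs|L|$ is a single point $p$, at which $\Gamma$, and hence $Y$, is smooth. We have $L|_\Gamma\sim2g^1_2+p$ and $2L|_\Gamma\sim K_\Gamma\sim5g^1_2$. Therefore $2p\sim g^1_2$.

Since $p$ is a smooth point, $|L|$ has no fixed divisor on $Y'$. The covering involution is a birational automorphism of the minimal model $Y'$, so it is an isomorphism in codimension one \cite[Theorem 3.52]{KM98}. It preserves a general member of $|L|$, and hence acts on $R$ as claimed.
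\end{proof}

\section{Horikawa threefolds}\label{sec:hor}

In this section we compute the rings of Horikawa threefolds and study their deformations. Put $S=\bC[x_0,\dots,x_4,y]$ with $\deg y=2$, and write $R=R^+\oplus R^-$ for the eigenspaces of $\iota$.

\subsection{Equations}

Let $\Lambda$ be a $2\times3$ matrix over $S$ whose columns $c_1,c_2,c_3$ have degrees $1,1,2$. Put $c_4=(m_1,m_2)^T$ with $\deg m_i=3$, and $\mu_{ij}=\det(c_i,c_j)$. These minors satisfy
\begin{equation}\label{eq:syz}
c_i\,\mu_{jk}-c_j\,\mu_{ik}+c_k\,\mu_{ij}=0 .
\end{equation}
Define
\[
\Sigma=S/(\mu_{12},\mu_{13},\mu_{23}),\qquad \Sigma^-=(Sm_1\oplus Sm_2)/(\mu_{14},\mu_{24},\mu_{34}).
\]
When $\Sigma$ has dimension four, the Hilbert--Burch complex
\begin{equation}\label{eq:HB}
0\to S(-4)^2\to S(-2)\oplus S(-3)^2\to S\to\Sigma\to0
\end{equation}
and its dual show that $\Sigma$ and $\Sigma^-$ are Cohen--Macaulay of dimension four, with Hilbert series independent of $\Lambda$.

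\begin{prop}\label{prop:eq}
The ring $R$ of a Horikawa threefold has the presentation \eqref{eq:main}. If $\Lambda$ consists of the first three columns, then $R^+=\Sigma$ and $R^-=\Sigma^-$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:double}, we have
\[
\textstyle\bigoplus_kH^0(\Gamma,kp)=\bC[u,v,w]/\bigl(w^2-F_{13}(u^2,v)\bigr),
\]
with $u,v,w$ of degrees $1,2,13$. The ring $R/(x_3,x_4)$ is its fifth Veronese subring, and $\iota$ acts by $w\mapsto-w$. The invariant part is generated by
\[
x_0=u^5,\quad x_1=u^3v,\quad x_2=uv^2,\quad y=v^5,
\]
and the anti-invariant part is generated over it by $m_1=u^2w$ and $m_2=vw$. The relations of the invariant ring and of this module are the minors of
\begin{equation}\label{eq:curve}
\begin{pmatrix}x_0&x_1&x_2^2&m_1\\x_1&x_2&y&m_2\end{pmatrix}.
\end{equation}
Indeed, the minors vanish, and the Hilbert series agree by the Hilbert--Burch complex and its dual.

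The sequence $x_3,x_4$ is regular on $R^+$ and on $R^-$, so generators and relations lift. Thus $R^+$ is a quotient of $S$, and $R^-=\Sigma^-$ for a lift $\Lambda$ of the first three columns of \eqref{eq:curve}. The minors of $\Lambda$ annihilate $R^-$, so they vanish in the domain $R$. Comparing Hilbert series gives $R^+=\Sigma$. The only remaining relations express $m_im_j$ as elements of $R^+$.

The linear entries of $\Lambda$ span a space of dimension $3$ or $4$, and we choose the coordinates $x_i$ so that they are as in \eqref{eq:main}. Column operations remove $x_0$ and $x_1$ from the upper right entry. Finally we take the lower right entry as the coordinate $y$.
\end{proof}

Conversely, suppose that $\Sigma$ is a normal domain of dimension four. Let $W(\Lambda)$ be the space of symmetric $2\times2$ matrices $P$ over $\Sigma_6$ whose columns are proportional to those of $\Lambda$. Such a matrix is determined by $P_{22}$. Each $P\in W(\Lambda)$ makes $\Sigma\oplus\Sigma^-$ a graded ring with Hilbert series \eqref{eq:hilb}. These rings vary in flat families with $(\Lambda,P)$, and defining a numerical quintic is an open condition on $(\Lambda,P)$.

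We say that $P$ is \emph{quadratic} if $P=\sum_{k,l\le3}h_{kl}c_kc_l^T$ with $h_{kl}=h_{lk}\in S$. Equivalently, $P_{22}$ lies in the square of the ideal generated by the second row of $\Lambda$. A quadratic $P$ extends over every deformation of $\Lambda$.

\subsection{The four strata}

Let $T$ be the quotient of $S$ by the entries of $\Lambda$. In the normal form \eqref{eq:main},
\[
T=\bC[x_3,x_4]/(\epsilon x_3,\bar g),\qquad \bar g=g(0,x_3,x_4).
\]

\begin{defn}
The \emph{type} of $\Lambda$, and of $Y$, is given by the following table. The stratum $\fM_i$ consists of the Horikawa threefolds of type $i$.
\[
\begin{array}{c|l|c|c}
\text{type}&\text{condition}&\text{codimension}&\dim T_6\\ \hline
0&\epsilon=1,\ x_3\nmid\bar g&0&0\\
1&\epsilon=1,\ x_3\mid\bar g&1&1\\
2&\epsilon=0,\ \bar g\ne0&2&2\\
\infty&\epsilon=0,\ \bar g=0&5&7
\end{array}
\]
\end{defn}

The codimension is taken in the $52$-dimensional space of all matrices $\Lambda$. A dependence among the four linear entries imposes two conditions. In types $1$ and $\infty$, the two entries of $c_3$ become proportional modulo the linear entries. They then lie in a space of dimension $2$, respectively $4$, so this imposes one, respectively three, conditions. The matrices of each type form an irreducible family, because in the normal form $g$ ranges over a linear space.

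\begin{lem}\label{lem:W}
We have $\dim W(\Lambda)=106+\dim T_6$.
\end{lem}

\begin{proof}
Let $V\subset\bA^6\times\bP^1_{[s,t]}$ be defined by the three equations $(t,-s)\Lambda=0$. The projection $V\to\Spec\Sigma$ is an isomorphism away from $\Spec T$, which has dimension at most two. Hence $V$ is an integral complete intersection, and $H^0(\cO_V)=\Sigma$ by normality. Sending a section $h$ to $(P_{11},P_{12},P_{22})=(s^2h,sth,t^2h)$ identifies $H^0(V,\cO_{\bP^1}(-2))_6$ with $W(\Lambda)$.

Twist the Koszul resolution of $\cO_V$ by $\cO_{\bP^1}(-2)$. Its terms have only first cohomology, and these groups form the complex
\[
0\to S(-4)^4\to\bigl(S(-2)\oplus S(-3)^2\bigr)^3\to\bigl(S(-1)^2\oplus S(-2)\bigr)^2\to S .
\]
The last map is given by the entries of $\Lambda$, so its cokernel is $T$. The only other homology is $H^0(V,\cO_{\bP^1}(-2))$, at the preceding term. The dimensions of $S_2,\dots,S_6$ are $16,40,86,166,296$. Therefore
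\[
\dim T_6-\dim W(\Lambda)=296-2(2\cdot166+86)+3(86+2\cdot40)-4\cdot16=-106 .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:star}
The pair $(Y_*,\cO(5))$ is a Horikawa threefold of type $\infty$, with $P$ of the form \eqref{eq:sym}. It lies in the closures of $\fM_0$, $\fM_1$ and $\fM_2$. In particular, all four strata are nonempty.
\end{prop}

\begin{proof}
Define $x_0,x_1,x_2,y,m_1,m_2$ by the monomials in the proof of Proposition \ref{prop:eq}. The ring of $(Y_*,\cO(5))$ is then given by \eqref{eq:main} and \eqref{eq:sym}, with
\[
\epsilon=0,\qquad g=x_2^2,\qquad \eta=y,\qquad f=x_0^5+x_3^5+x_4^5 .
\]
Where all $x_i$ vanish, both $y$ and $m_2$ are nonzero, so $L$ is invertible. Outside the origin, the affine hypersurface defining $Y_*$ is singular only along five orbits, with transversal singularity $w^2=v^{13}+uz$. This is rational, so the quotient $Y_*$ has rational singularities. The weights add up to the degree $26$, so $\omega_{Y_*}$ is trivial. Thus $Y_*$ is a numerical quintic.

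Write $x_3^5+x_4^5=qr$ with $\deg q=2$. Replace $g$ by $x_2^2+sq$ and keep $f$ and $\eta$. For small $s\ne0$ this gives a Horikawa threefold of type $2$. On it we have $x_1y=x_2^3+sx_2q$, and so
\[
P_{22}=x_2f+y^3=x_0^4x_1^2+s^{-1}r\,(x_1y-x_2^3)+y^3\in(x_1,x_2,y)^2 .
\]
Hence $P$ is quadratic, and it follows every deformation of $\Lambda$. Add to the lower left entry of $\Lambda$ a small nonzero linear form $\ell(x_3,x_4)$. The result has type $1$ if $\ell$ divides $q$, and type $0$ otherwise.
\end{proof}

\begin{prop}\label{prop:dim}
The strata $\fM_0,\fM_1,\fM_2,\fM_\infty$ are irreducible of dimensions $100$, $100$, $100$, $102$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:W} and Proposition \ref{prop:star}, the pairs $(\Lambda,P)$ of a given type that define numerical quintics form a nonempty open subset of a vector bundle over an irreducible base. The four total spaces have dimensions $52+106$, $51+107$, $50+108$ and $47+113$.

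To present a given ring $R$, we choose a basis of $R_1$, an element $y\in R_2$, a basis of $R_3^-$, and minimal relations for $R^-$. These choices have $25$, $15$, $4$ and $4+11$ parameters. Two choices give the same $(\Lambda,P)$ exactly when they differ by a graded automorphism of $R$, and these form a group of dimension one. So the fibers of the map to $\fM$ have dimension $58$.
\end{proof}

\begin{prop}\label{prop:general}
A general member of $\fM_0$ is smooth and has a nonconstant morphism to $\bP^1$. For every member of $\fM_2$ the matrix $P$ has the form \eqref{eq:sym}, and a general member has two nodes and no other singularities.
\end{prop}

\begin{proof}
Take $g$ nondegenerate. Then $\Spec\Sigma$ is smooth where $\Lambda\ne0$. Indeed, where the second row is $\lambda$ times the first, we can eliminate three coordinates. Where the first row is $\lambda$ times the second, with $\lambda$ near $0$, we can eliminate $x_0$ and $x_1$, and the remaining equation $g=\lambda y$ is smooth. On this open set $\Sigma^-$ is invertible, and the quadratic elements of $W(\Lambda)$ have no common zero. By Bertini's theorem, the double cover defined by a general $P$ is smooth there. In type $0$ the matrix $\Lambda$ has no zero on $Y$. So $Y$ is smooth, and the ratio of the rows is a morphism to $\bP^1$.

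In type $2$, the matrices \eqref{eq:sym} are those with $P_{22}\in(x_2,y^2)$. By \eqref{eq:HB}, the multiples of $x_2$ in $\Sigma_6$ form a space of dimension $\dim\Sigma_5=104$. Since $\Sigma/(x_0,x_1,x_2)=\bC[x_3,x_4,y]$, the multiples of $y^2$ contribute at least four more dimensions. By Lemma \ref{lem:W} we obtain all of $W(\Lambda)$.

For general $g$ and $f$, the matrix $\Lambda$ vanishes at two points of $Y$, and $f\neq0$ at both. There the equations $m_im_j=P_{ij}$ eliminate $x_0,x_1,x_2$. What remains is the node $ym_1=gm_2$, in the local coordinates $y,g,m_1,m_2$.
\end{proof}

\subsection{Deformation theory}

We begin with the smoothing of Griffin and Reid.

\begin{prop}\label{prop:suff}
A Horikawa threefold with $\epsilon=0$ and $P$ of the form \eqref{eq:sym} lies in $\fQ$.
\end{prop}

\begin{proof}
Consider the equations $m_im_j=P_{ij}$ together with
\begin{equation}\label{eq:smoothing}
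\begin{aligned}
x_0x_2-x_1^2&=-\tau^2\eta,&\qquad x_0y-x_1g&=\tau m_1,&\qquad x_1y-x_2g&=\tau m_2,\\
ym_1-gm_2&=\tau f,& x_0m_2-x_1m_1&=\tau\eta g,& x_1m_2-x_2m_1&=\tau\eta y .
\end{aligned}
\end{equation}
At $\tau=0$ they define $R$. For $\tau\ne0$ we solve for $m_1$ and $m_2$. Direct substitution reduces all the other equations to
\begin{equation}\label{eq:two}
x_0x_2-x_1^2=-\tau^2\eta,\qquad x_0y^2-2x_1gy+x_2g^2=\tau^2f .
\end{equation}
Since $L$ is invertible, $Y$ does not contain the coordinate point of $y$. So $y$ occurs in $\eta$, and the first equation eliminates it. We are left with $\bC[x_0,\dots,x_4]$ modulo one quintic. Its Hilbert function is at least that of $R$, hence equal to it for general $\tau$ by semicontinuity. Thus the family is flat at $\tau=0$.
\end{proof}

For the converse, write $R=S[m_1,m_2]/I$. The space $T^1$ of graded first order deformations of $R$ is the quotient of $\Hom(I,R)_0$ by the derivations. Let $T^{1,-}$ be its anti-invariant part under $\iota$.

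\begin{lem}\label{lem:odd}
If $T^{1,-}\ne0$, then $\epsilon=0$ and $P$ has the form \eqref{eq:sym}.
\end{lem}

\begin{proof}
Let $\xi\in\Hom(I,R)_0$ be anti-invariant, and put $\xi_{ij}=\xi(\mu_{ij})$. Then $\xi_{12}\in R_2^-=0$, the elements $\xi_{13},\xi_{23}$ are linear combinations of $m_1,m_2$, and $\xi_{i4}\in\Sigma$. The syzygy \eqref{eq:syz} for $(1,2,3)$ gives $x_0\xi_{23}=x_1\xi_{13}$. The only relations in $R_4^-$ are
\[
x_0m_2=(x_1+\epsilon x_3)m_1,\qquad x_1m_2=x_2m_1 .
\]
Hence $(\xi_{13},\xi_{23})=\tau(m_1,m_2)$ for a constant $\tau$ with $\epsilon\tau=0$.

\smallskip
\textbf{Case 1: $\tau\ne0$.}
Then $\epsilon=0$. The syzygy for $(1,2,4)$ gives $x_0\xi_{24}=x_1\xi_{14}$. As $\Sigma/(x_1,x_2,y)=\bC[x_0,x_3,x_4]$, we get $\xi_{24}\in(x_1,x_2,y)$. The syzygy for $(2,3,4)$ gives
\[
\tau P_{22}=\tau m_2^2=y\xi_{24}-x_2\xi_{34}.
\]
Since $x_1y=x_2g$, we conclude that $P_{22}\in(x_2,y^2)$. This is \eqref{eq:sym}.

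\smallskip
\textbf{Case 2: $\tau=0$.}
We show that $\xi$ is induced by a derivation. By \eqref{eq:syz}, the vector $(\xi_{14},\xi_{24},\xi_{34})$ is proportional to the rows of $\Lambda$. So it lies in the submodule of $\Sigma^3$ generated by the rows, away from $\Spec T$. This submodule is isomorphic to $\Sigma^-$, which is Cohen--Macaulay, and $\Spec T$ has codimension at least two. Hence the vector is a combination of the rows everywhere. After subtracting a derivation $m_i\mapsto b_i\in\Sigma_3$, we may assume that $\xi$ kills all $\mu_{ij}$.

Put $p_{ij}=m_im_j-P_{ij}$. The element $m_kp_{ij}-m_ip_{kj}$ is linear in $m_1,m_2$ and vanishes in $R$, so it lies in the ideal generated by the minors. It follows that $\xi(p_{ij})=\varphi\,m_im_j$ for some $\varphi$ in the fraction field of $R$. The elements $b_i=\varphi m_i$ satisfy $b_i\Sigma^-\subset\Sigma^-$, so they lie in the normal ring $\Sigma$. The derivation $m_i\mapsto b_i/2$ kills the minors and sends $p_{ij}$ to $\varphi m_im_j$. Thus it induces $\xi$.
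\end{proof}

\begin{prop}\label{prop:nec}
If a Horikawa threefold lies in $\fQ$, then $\epsilon=0$ and $P$ has the form \eqref{eq:sym}.
\end{prop}

\begin{proof}
By Lemma \ref{lem:odd} it suffices to show that $T^{1,-}\ne0$. Consider the Hilbert scheme of graded ideals of $S[m_1,m_2]$ \cite{HS04}. The group of graded automorphisms acts on it, and the element $\iota:m_i\mapsto-m_i$ fixes $[I]$. Choose an $\iota$-invariant slice transversal to the orbit of $[I]$. Its tangent space is $T^1$.

If $T^{1,-}=0$, then $\iota$ acts trivially on this tangent space, and hence on the slice near $[I]$. Every graded ring near $R$ then has an involution which is trivial in degree one and nontrivial in degree three. Such a ring is not generated in degree one, so it is not the ring of a quintic hypersurface.
\end{proof}

\section{Limits on which the hyperplane class is not Cartier}\label{sec:weil}

In this section we construct the degenerations needed for Theorem \ref{mthm:Weil}. For a finite group $G\subset\SL_2$, a singular point of a one-parameter family has \emph{type $G$} if the family is analytically isomorphic there to $\det:\Mat/G\to\bC$. The group $G$ acts freely on $\Mat\setminus\{0\}$ and preserves the volume form of $\Mat_0$. So $\Mat_0/G$ is an isolated Gorenstein canonical singularity whose link has fundamental group $G$.

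\begin{prop}\label{prop:SL2}
There are three one-parameter degenerations of smooth quintics, on which $\cO(12)$ extends to a relatively ample line bundle, whose singular points have exactly the following types:
\begin{enumerate}
\item $\{\pm1\}$;
\item binary dihedral of order $12$, and cyclic of order $3$;
\item binary tetrahedral, and binary dihedral of order $16$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), take $(q(x)=ty,\ F(x,y)=0)\subset\bP(1^5,2)\times\bA^1_t$, with $q$ and $F$ general of degrees $2$ and $5$. By Bertini's theorem, the central fiber is smooth away from the coordinate point of $y$. In the orbifold chart $y=1$, the hypersurface $F=0$ is smooth at the origin and $q$ restricts to a Morse function on it. This is a point of type $\{\pm1\}$.

For (2), let $V$ be the sum of the space of binary cubics and a trivial representation with coordinate $u$. For (3), let $V$ be the space of binary quartics. Consider
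\[
\mathcal X=(\bP(V)\times\Mat)\git\SL_2=\Proj\,\bigl(\bC[V]\otimes\bC[\Mat]\bigr)^{\SL_2},
\]
graded by the degree in $V$. It is flat over the line with coordinate $t=\det$. For $t\ne0$ the matrices of determinant $t$ form an $\SL_2$-torsor, so $\mathcal X_t\cong\bP^4$. The central fiber $\mathcal X_0$ contains the curve $\Theta=\bP(V)\git\SL_2$ on which the matrix is zero. Let $F$ be a lift of a general element of degree $5$ of the ring of $\mathcal X_0$, and put $\mathcal Y=(F=0)$.

We first show that $\mathcal Y_0\setminus\Theta$ is smooth. The invariants on $V\times\Mat_0$ are spanned by the covariants of $V$, evaluated on linear combinations of the columns of the matrix. Take a nonzero matrix in $\Mat_0$, and choose coordinates so that its image is spanned by $(1,0)$. Write the binary form as $\sum\binom dia_iX_0^{d-i}X_1^i$, where $a_i$ has weight $d-2i$. The value of a covariant of order $\lambda$ at $(1,0)$ has weight $\lambda$. As $d\le4$, all covariants of positive order vanish when $a_0=a_1=0$. On the other hand, the form, its Hessian and their Jacobian have degrees $1,2,3$, and up to constants their values are
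\[
a_0,\qquad a_0a_2-a_1^2,\qquad a_0^2a_3-3a_0a_1a_2+2a_1^3 .
\]
Hence the preimage of $\mathcal X_0\setminus\Theta$ is the locus where the matrix is nonzero and $(a_0,a_1)\ne0$, and the sections of degree $5$ have no base point there. The stabilizer of the matrix is unipotent and acts freely on this part of $\bP(V)$. So $\mathcal X_0\setminus\Theta$ is a free quotient of a smooth variety, and $\mathcal Y_0\setminus\Theta$ is smooth by Bertini's theorem.

On $\Theta$, the section $F$ is a general invariant of $V$ of degree $5$. In case (2) it is $u(\alpha\delta+\beta u^4)$, where $\delta$ is the discriminant of the cubic. In case (3) it is the product $g_2g_3$ of the two basic invariants. In each case its zero divisor in $\bP(V)^{\rm ss}$ is the reduced union of two stable orbits. In case (2) these consist of nondegenerate cubics with $u=0$ and with $u\ne0$. In case (3) they consist of the equianharmonic and the harmonic quartics. Their stabilizers are the groups $G$ in the statement.

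By Luna's slice theorem \cite{Lun73}, near such a point $\mathcal X$ is $(\bC\times\Mat)/G$, and $F$ vanishes to first order on $\bC\times\{0\}$. So $(F=0)$ projects isomorphically and equivariantly to a neighborhood of $0\in\Mat$. This is a point of type $G$.

Finally, $\cO(1)$ is invertible away from the singular points. At each singular point one of the sections $y,\delta,g_2,g_3$ is nonzero, and their degrees divide $12$.
\end{proof}

\section{Proof of main theorems}\label{sec:proofs}

\subsection{The moduli space of numerical quintics}

\begin{proof}[Proof of Theorem \ref{mthm:class}]
Part (1) follows from Propositions \ref{prop:double} and \ref{prop:eq}. Part (2) follows from Propositions \ref{prop:suff} and \ref{prop:nec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm:moduli}]
The space $\fM$ is the disjoint union of the irreducible sets $\fQ^\circ,\fM_0,\fM_1,\fM_2,\fM_\infty$. By Propositions \ref{prop:general} and \ref{prop:suff} we have $\fM_2\subset\fQ$. Every point of $\fQ\setminus\fQ^\circ$ is given by \eqref{eq:sym} with $\epsilon=0$, and perturbing $g$ moves it into $\fM_2$. Together with Proposition \ref{prop:general}, this proves (2) and (3).

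The set $\fQ^\circ$ is open of dimension $101$, so $\fQ$ is a component. By Proposition \ref{prop:dim} the stratum $\fM_\infty$ has the largest dimension, so its closure is a component. The quadric $Z$ has rank four on $\fM_0\cup\fM_1$ and rank three on $\fM_2\cup\fM_\infty$. Hence $\fM_0$ and $\fM_1$ meet neither $\fQ$ nor $\overline{\fM}_\infty$. They are disjoint and of equal dimension, so their closures are two further components. This proves (1). Part (4) follows from Proposition \ref{prop:star}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:GH}]
By Theorem \ref{mthm:moduli}, the threefold $Y_*$ smooths to quintics, which have $b_2=1$, and to members of $\fM_0$, which have $b_2\ge2$. In any polarized smoothing of a Calabi--Yau variety with canonical singularities, the Ricci-flat metrics converge to the metric completion of the regular locus of the central fiber, with its singular Ricci-flat metric \cite{DS14,RZ13}. This limit depends only on $(Y_*,L)$.
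\end{proof}

\subsection{Gorenstein degenerations of $\bP^4$}

\begin{proof}[Proof of Theorem \ref{mthm:K}]
If $Y$ is a hypersurface we take $X=\bP^4$. Otherwise $Y$ is given by \eqref{eq:main} and \eqref{eq:sym}. Replace $f$ by a new variable $z$ of degree $5$, let $A$ be the resulting ring, and put $X=\Proj A$. Then $z-f$ is a nonzerodivisor with quotient $R$. So $A$ is Gorenstein and $\omega_X\cong\cO_X(-5)$. The sections $x_i^5$, $ym_2$ and $z$ have no common zero. Hence $K_X$ is Cartier, and $L=\cO_X(1)$ is Cartier away from the coordinate point $o$ of $z$. With $z$ in place of $f$, the equations \eqref{eq:two} eliminate both $y$ and $z$. So \eqref{eq:smoothing} is a $\bQ$-Gorenstein smoothing of $X$ to $\bP^4$.

We show that $X$ has rational singularities. This holds near the ample divisor $Y$ by \cite{Elk78}. Thus $X$ is normal, with at most finitely many irrational points. On a log resolution $h:\widetilde X\to X$, Kawamata--Viehweg vanishing gives $H^1(X,\mathcal J)=0$ for
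\[
\mathcal J=h_*\cO_{\widetilde X}\bigl(K_{\widetilde X}+\lceil4h^*L\rceil\bigr)\subset\cO_X(-L).
\]
The cokernel of this inclusion has finite length, and $H^0(X,-L)=0$. So the cokernel vanishes. Where $L$ is Cartier this says that $h_*\omega_{\widetilde X}=\omega_X$, so $X\setminus\{o\}$ has rational singularities.

In the orbifold chart $z=1$ at $o$, the equations $m_im_j=P_{ij}$ eliminate $x_0,x_1,x_2$. The chart is thus a normal hypersurface in the coordinates $y,m_1,m_2,x_3,x_4$, and its equation divides $ym_1-gm_2$. Since $g$ vanishes to order at least two, the chart is smooth or of the form $ab=\theta(m_2,x_3,x_4)$ with $\theta\ne0$. Such a singularity is rational. Hence $X$ is a Gorenstein canonical Fano variety.

By inversion of adjunction $(X,Y)$ is plt. It deforms to $\bP^4$ with a smooth quintic, and Theorem \ref{thm:ADL} shows that $(X,cY)$ is K-stable for $c\in(c_4,1)$.

Conversely, let $(X',cY)$ be a point of the K-moduli space as in the statement, and let $L$ be the limit of the hyperplane class. Then $[(Y,L|_Y)]\in\fQ$. Let $A'=\bigoplus_kH^0(X',kL)$, and let $z'\in A'_5$ be the equation of $Y$. Since $H^1(X',kL)=0$ for all $k$, we have $A'/(z')=R$.

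If $Y$ is a hypersurface $(F=0)$, the only relation of $A'$ is $F=\gamma z'$ with $\gamma\in\bC$. Otherwise, the minors of degree at most $4$ vanish in $A'$, and then so does $\mu_{34}$ by \eqref{eq:syz}. The remaining relations are $m_im_j=P_{ij}+z'\lambda_{ij}$ with $\lambda_{ij}$ linear. The columns of the symmetric matrix $(\lambda_{ij})$ are proportional to $(x_0,x_1)^T$ on the quadric $x_0x_2=x_1^2$. This forces $(\lambda_{11},\lambda_{12},\lambda_{22})=\gamma(x_0,x_1,x_2)$ with $\gamma\in\bC$.

In either case $\gamma=0$ would make $X'$ the cone over $Y$, which is not klt. So $\gamma\ne0$. Thus $X'=\bP^4$ in the first case, and in the second the substitution $z=f+\gamma z'$ gives $(X',Y)\cong(X,Y)$.
\end{proof}

\subsection{Further divisors}

\begin{proof}[Proof of Theorem \ref{mthm:Weil}]
Let $Y$ be one of the three central fibers in Proposition \ref{prop:SL2}, and let $p$ be its point of type $G$, where $G$ is the first group listed. The threefold $Y$ is irreducible with Gorenstein canonical singularities. The relative canonical bundle is trivial on the other fibers, hence on $Y$. So $Y$ defines a point of $\fQ_{12}$.

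The first order deformations of an isolated singularity of depth at least three are given by $H^1$ of the tangent sheaf of its punctured neighborhood \cite{Sch71}. Therefore $T^1(\Mat_0/G)=T^1(\Mat_0)^G=\bC$, and $\det:\Mat/G\to\bC$ is the miniversal deformation. A chart of $\fQ_{12}$ at $[Y]$ thus maps to the deformation space $(\bC,0)$ of the point $p$. This map is nonconstant on every branch, because smooth quintics are dense. Its zero locus is a divisor along which the singularity $\Mat_0/G$ persists, and we take one of its components.

The same argument applies at the other singular point, if there is one. So the general member of this component has only singularities that occur on $Y$. The three lists in Proposition \ref{prop:SL2} are disjoint, and hence the three divisors are distinct.

By Theorem \ref{mthm:moduli}(2), the general member of any divisor in $\fQ$ has only hypersurface singularities. An isolated threefold hypersurface singularity has a simply connected link, so it is not $\Mat_0/G$. Hence none of the three divisors lies in the image of $\fQ$.
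\end{proof}

\begin{thebibliography}{ADL23}

\bibitem[ADL23]{ADL} K. Ascher, K. DeVleming, and Y. Liu. K-stability and birational models of moduli of quartic K3 surfaces. \emph{Invent. Math.} 232 (2023).

\bibitem[ADL24]{ADL19} K. Ascher, K. DeVleming, and Y. Liu. Wall crossing for K-moduli spaces of plane curves. \emph{Proc. Lond. Math. Soc.} 128 (2024).

\bibitem[Dav13]{Dav13} R. Davies. Classification and properties of hyperconifold singularities and transitions. arXiv:1309.6778.

\bibitem[DS14]{DS14} S. Donaldson and S. Sun. Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry. \emph{Acta Math.} 213 (2014).

\bibitem[Elk78]{Elk78} R. Elkik. Singularit\'es rationnelles et d\'eformations. \emph{Invent. Math.} 47 (1978).

\bibitem[Gri85]{Gri85} E. Griffin. Families of quintic surfaces and curves. \emph{Compositio Math.} 55 (1985).

\bibitem[Gro97]{Gro97} M. Gross. The deformation space of Calabi--Yau $n$-folds with canonical singularities can be obstructed. In \emph{Mirror symmetry II}, Amer. Math. Soc., 1997.

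\bibitem[HS04]{HS04} M. Haiman and B. Sturmfels. Multigraded Hilbert schemes. \emph{J. Algebraic Geom.} 13 (2004).

\bibitem[Hor75]{Hor75} E. Horikawa. On deformations of quintic surfaces. \emph{Invent. Math.} 31 (1975).

\bibitem[Kaw88]{Kaw88} Y. Kawamata. Crepant blowing-up of 3-dimensional canonical singularities and its application to degenerations of surfaces. \emph{Ann. of Math.} 127 (1988).

\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori. \emph{Birational geometry of algebraic varieties}. Cambridge University Press, 1998.

\bibitem[LO19]{LO19} R. Laza and K. O'Grady. Birational geometry of the moduli space of quartic K3 surfaces. \emph{Compos. Math.} 155 (2019).

\bibitem[Lun73]{Lun73} D. Luna. Slices \'etales. \emph{M\'em. Soc. Math. France} 33 (1973).

\bibitem[May72]{May72} A. Mayer. Families of K-3 surfaces. \emph{Nagoya Math. J.} 48 (1972).

\bibitem[Mor75]{Mor75} S. Mori. On a generalization of complete intersections. \emph{J. Math. Kyoto Univ.} 15 (1975).

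\bibitem[OS20]{OS20} J. C. Ottem and S. Schreieder. On deformations of quintic and septic hypersurfaces. \emph{J. Math. Pures Appl.} 135 (2020). arXiv:1810.12711.

\bibitem[Pop87]{Pop87} V. L. Popov. Contraction of the actions of reductive algebraic groups. \emph{Math. USSR-Sb.} 58 (1987).

\bibitem[Rei90]{Rei90} M. Reid. Infinitesimal view of extending a hyperplane section -- deformation theory and computer algebra. In \emph{Lecture Notes in Math.} 1417, Springer, 1990, 214--286.

\bibitem[Rei]{Rei} M. Reid. Fun in codimension 4. Preprint, University of Warwick.

\bibitem[RZ13]{RZ13} X. Rong and Y. Zhang. Degenerations of Ricci-flat Calabi--Yau manifolds. \emph{Commun. Contemp. Math.} 15 (2013).

\bibitem[Sch71]{Sch71} M. Schlessinger. Rigidity of quotient singularities. \emph{Invent. Math.} 14 (1971).

\bibitem[Vie95]{Vie95} E. Viehweg. \emph{Quasi-projective moduli for polarized manifolds}. Springer, 1995.

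\end{thebibliography}

\end{document}
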